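\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\rA}{\mathrm{A}}
\newcommand{\rF}{\mathrm{F}}
\newcommand{\rG}{\mathrm{G}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\pl}{\preccurlyeq}
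\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\disc}{disc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Heights of special subvarieties]{Nondivergence along centralizers and the height conjectures of Daw and Ren}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a totally geodesic subspace of a symmetric space, attached to a semisimple $\Q$-subgroup $\bH$, and suppose that $Y$ meets a fixed fundamental set of an arithmetic lattice $\Gamma$. We show that a fixed power of the volume of $Y$ modulo $\Gamma$ bounds the height of $\bH$, the lattice elements needed to carry the points of $Y$ into the fundamental set, and a set of generators of $\Gamma\cap\bH$. The bounds hold however deep in the cusp $Y$ lies. We deduce, for every Shimura variety, the two height conjectures made by Daw and Ren in their approach to the Zilber--Pink conjecture. The proof starts from the push-out argument of Margulis and Zhang--Zhang.
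\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $\bG$ be a connected semisimple $\Q$-group of adjoint type, viewed inside $\GL(\fg)$, and let $\Gamma\leq\bG(\Q)$ be an arithmetic lattice. Bold letters stand for algebraic groups, Roman letters for their real points and Gothic letters for real Lie algebras. A superscript $+$ marks the analytic identity component.

A point $x$ of the symmetric space $X$ of $\rG$ is a Cartan involution $\theta_x$ of $\fg$, whose $(-1)$-eigenspace we call $\fp_x$. The Killing form $B$ gives a Riemannian metric on $X$ and inner products $\langle v,w\rangle_x:=-B(v,\theta_xw)$ on $\fg$. We fix $x_0\in X$, with stabilizer $\rK$, and drop the subscript from norms when $x=x_0$. The operator norm on $\rG$ satisfies $\norm{g^{-1}}=\norm{g}$. We also fix a $\Gamma$-stable lattice $\fg_\Z\subset\fg$ of rational vectors that is closed under the bracket. The \emph{height} $\hgt(L)$ of a rational subspace $L$ is the covolume of $L\cap\fg_\Z$ in $L$, and $\hgt(\bH):=\hgt(\fh)$ for a $\Q$-subgroup $\bH$.

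Finally we fix a fundamental set made of Siegel sets,
\[
\cF=J\,\omega\,\rA_t\,x_0,\qquad \Gamma\cF=X
\]
(see \cite{Bo69}). Here $J\subset\bG(\Q)$ is finite, $\bP$ is a minimal parabolic $\Q$-subgroup and $\omega\subset\rP$ is compact. The group $\rA$ is the identity component of a $\theta_{x_0}$-stable $\rP$-conjugate of a maximal $\Q$-split torus of $\bP$, and $\rA_t$ is the part of $\rA$ on which all simple roots are at least $t>0$.

\begin{defi}
A connected semisimple $\Q$-subgroup $\bH\leq\bG$, possibly trivial, is of \textbf{noncompact type} if none of its $\Q$-simple factors has compact real points. For such a group put
\[
X(\bH):=\{x\in X\mid \theta_x\fh=\fh\}.
\]
An orbit $Y=\rH x=\rH^+x$ with $x\in X(\bH)$ is called a \textbf{periodic subspace} with group $\bH$. We write $\Gamma_Y$ for its stabilizer in $\Gamma$ and $\Vol(Y)$ for the volume of $\Gamma_Y\bs Y$, which is $1$ if $Y$ is a point.
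\end{defi}

A periodic subspace is totally geodesic, and $\Vol(Y)$ is the volume of its image in $\Gamma\bs X$. By Borel and Harish-Chandra \cite{BHC62}, this volume is finite and only finitely many $\Gamma$-translates of $Y$ meet $\cF$. Our aim is to control these translates by $\Vol(Y)$ alone.

Two kinds of estimates are available. Daw and Orr \cite{DO22} made the argument of \cite{BHC62} quantitative in terms of the length of a vector in an auxiliary representation, and this length was then estimated in particular cases \cite{DO22,DO23,Bh25}. Homogeneous dynamics produces small lattice elements in terms of the volume together with the injectivity radius \cite{LM16,MST23}. However, the centralizer of $\rH$ can carry $Y$ arbitrarily far into the cusp without changing its volume. The following theorem is uniform in this motion.

\begin{thm}\label{thmMain}
There is $\kappa>0$, depending only on the data fixed above, with the following property. Let $Y$ be a periodic subspace with group $\bH$ that meets $\cF$, and put $T:=2+\Vol(Y)$. Then
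\begin{enumerate}
\item $\hgt(\bH)\leq T^\kappa$;
\item whenever $\gamma\in\Gamma$ and $\gamma Y$ meets $\cF$, there is $\lambda\in\Gamma\cap\rH$ with $\norm{\gamma\lambda}\leq T^\kappa$;
\item $\Gamma\cap\rH$ is generated by its elements of norm at most $T^\kappa$.
\end{enumerate}
\end{thm}

The lattice $\Gamma$ need not be a congruence subgroup, and $\rH$ may have compact factors.

\subsection{Complements}
Let $\disc(\bH)$ be the absolute value of the determinant of $B$ on $\fh\cap\fg_\Z$. It is a positive integer that depends only on the $\Gamma$-conjugacy class of $\bH$. One step of the proof is the following comparison.

\begin{thm}\label{thmDisc}
There is $\kappa>0$ such that every periodic subspace $Y$ with group $\bH$ satisfies
\[
\disc(\bH)\leq(2+\Vol(Y))^\kappa,\qquad \Vol(Y)\leq(2+\disc(\bH))^\kappa .
\]
\end{thm}

Comparisons of this kind go back to \cite[Proposition 17.1]{EMV09}, where the centralizer is finite. See also \cite[Appendix B]{EMMV20}, \cite{Wi24} and \cite[Appendix A]{ELMW25}. In the last of these, which concerns adelic periods, one inequality carries a factor measuring the depth of the orbit in the cusp, and the authors suggest that it may be unnecessary. Neither inequality above has such a factor.

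The two theorems together give small generators in terms of the height.

\begin{thm}\label{thmGen}
There is $\kappa>0$ such that, for every $\bH\leq\bG$ of noncompact type, $\Gamma\cap\rH$ is generated by its elements of norm at most $(2+\hgt(\bH))^\kappa$.
\end{thm}

For orthogonal groups a bound of this shape, with explicit exponents, is due to Li and Margulis \cite{LM16}.

\subsubsection{Example}
Take $\bG=\mathrm{PGL}_2^3$ and $\Gamma=\mathrm{PSL}_2(\Z)^3$, and let $\cF$ be the cube of the usual Siegel set in the upper half plane. For an integer $N\geq1$ and a real $s\geq1$, the subspace
\[
Y=\{(z,Nz,is)\mid \operatorname{Im}z>0\}
\]
is periodic and meets $\cF$. Its volume is proportional to the index of $\Gamma_0(N)$ and does not depend on $s$, while its image leaves every compact set as $s\to\infty$. Here $\hgt(\bH)\asymp N^2$, and every generating set of $\Gamma_0(N)$ contains a matrix with an entry of size at least $N$. So a power of $T$ is needed in items (1) and (3).

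\subsection{Consequences for Shimura varieties}
Let $(\bG_1,\mathfrak X)$ be a Shimura datum, $X$ a connected component of $\mathfrak X$, and $K_f\leq\bG_1(\mathbb A_f)$ a compact open subgroup. Put $\Gamma_1:=\bG_1(\Q)_+\cap K_f$ and let $\pi:X\to S:=\Gamma_1\bs X$ be the quotient map. The notation above applies to the adjoint group $\bG$ of $\bG_1$ and the image $\Gamma$ of $\Gamma_1$. A \emph{pre-special} (resp.\ \emph{pre-weakly special}) subvariety is an irreducible component of the preimage in $X$ of a special (resp.\ weakly special) subvariety of $S$. Degrees are taken in the Baily--Borel compactification.

Give $\bG_1$ coordinates by a faithful $\Q$-representation. Give $X$ real coordinates in which the action is semialgebraic over the real algebraic numbers, for instance by a Harish-Chandra realization. For a real number $u$, let $H_d(u)$ be the least size of the largest coefficient of a nonzero integer polynomial of degree at most $d$ that vanishes at $u$, or $\infty$ if there is none. For a tuple take the maximum.

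We use the complexity of Daw and Ren \cite[Section 10]{DR18}. Let $P$ be a special point with Mumford--Tate torus $\bT$. Then $\Delta(P)$ is the larger of two numbers: the absolute discriminant of the splitting field of $\bT$, and the index of $K_f\cap\bT(\mathbb A_f)$ in the maximal compact subgroup of $\bT(\mathbb A_f)$. For a special subvariety $Z$,
\[
\Delta(Z):=\max\bigl\{\deg Z,\ \min\{\Delta(P)\mid P\in Z\text{ special}\}\bigr\}.
\]

In extending the Pila--Zannier strategy to the Zilber--Pink conjecture, Daw and Ren conjectured two height bounds, one for lattice elements and one for pre-special subvarieties. These are hypotheses (4) and (2) in the introduction of \cite{DR18}, and they are formulated in Section 12 of that paper. We prove both. The first holds even for weakly special subvarieties.

\begin{thm}\label{thmLattice}
There is $\kappa>0$ such that, if $Y$ is a pre-weakly special subvariety meeting $\cF$ and $z\in\cF$ satisfies $\pi(z)\in\pi(Y)$, then $z\in\gamma Y$ for some $\gamma\in\Gamma_1$ with
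\[
H_1(\gamma)\leq(2+\deg\pi(Y))^\kappa .
\]
\end{thm}

\begin{thm}\label{thmParam}
There are $d,\kappa>0$ and a finite set $\cR$ of semisimple $\Q$-subgroups of $\bG_1$ such that every pre-special subvariety $Y$ meeting $\cF$ has the form $g\rF^+g^{-1}x$, with $\bF\in\cR$, $g\in\rG_1$, $x\in X$ and
\[
H_d(g,x)\leq(2+\Delta(\pi(Y)))^\kappa .
\]
\end{thm}

Both statements were verified in \cite{DR18} for products of modular curves. For points, Theorem \ref{thmParam} is the theorem of Daw and Orr \cite{DO16}, which we use. Versions in which the complexity is the discriminant of an endomorphism ring are known for subvarieties of $\mathcal A_g$ of simple PEL type \cite{DO22,DO23,Bh25}. The survey \cite{Da25} discusses the general problem under the name of parameter height bounds. Theorem \ref{thmParam} also bounds the number of special subvarieties of complexity at most $T$ by a power of $T$; their finiteness is due to Urbanik \cite{Ur23}.

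\begin{coro}\label{coroZP}
The Zilber--Pink conjecture holds for all pure Shimura varieties if and only if the large Galois orbits conjecture \cite[Conjecture 11.1]{DR18} does.
\end{coro}

The recent preprint \cite{PH26} reports a reduction of the Zilber--Pink conjecture to a large Galois orbit conjecture. We have not been able to check which complexity is used in the work it refers to, and we claim no priority for the existence of such a reduction. We prove nothing about Galois orbits themselves.

\subsection{Organization}
In section \ref{secNondiv} we adapt the argument of Han Zhang and Runlin Zhang \cite{ZZ21} to move a periodic subspace out of the cusp. Theorem \ref{thmDisc} is deduced from this and property $(\tau)$ in section \ref{secDisc}. Section \ref{secMain} contains an inequality for Siegel sets and the proofs of Theorems \ref{thmMain} and \ref{thmGen}. Shimura varieties are treated in section \ref{secShimura}.

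Constants may depend on the fixed data, but never on $\bH$ or $Y$. We write $a\pl b$ if $a\leq(2+b)^\kappa$ for such a constant $\kappa$. This relation is transitive.

\section{Non-divergence along the centralizer}\label{secNondiv}

Let $n:=\dim\fg$ and let $\bH$ be of noncompact type. The set $X(\bH)$ is nonempty by \cite{Mo55}, and it is stable under $\rH$ and under the centralizer of $\rH$. The goal of this section is the following.

\begin{prop}\label{propPush}
There is a compact set $\Omega\subset X$ such that $X(\bH)$ meets $\Gamma\Omega$ for every $\bH$ of noncompact type.
\end{prop}

When $\rH$ has no compact factors, this can be deduced from \cite{ZZ21,ZZ22}. Shimura varieties force us to allow compact factors, so we give a full proof. Its scheme is that of \cite[Section 2]{ZZ21}, which extends an argument of Margulis \cite[Appendix]{TW03}. One looks only at invariant rational subspaces, finds one that contains all those of nearly minimal covolume, and expands it by an element of the centralizer.

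Let $\rM\leq\rH$ be the connected subgroup whose Lie algebra $\fm$ is the sum of the noncompact simple ideals of $\fh$. The smallest $\Q$-subgroup containing $\rM$ is normalized by the Zariski dense subgroup $\bH(\Q)$, so it is normal in $\bH$. A $\Q$-simple factor of $\bH$ not contained in it would be compact. Hence
\begin{equation}\label{eqDense}
\text{every $\Q$-subgroup of $\bG$ that contains $\rM$ contains $\bH$.}
\end{equation}
Borrowing a term from \cite{ZZ21}, call a subspace of $\fg$ \textbf{eligible} if it is rational and $\rM$-stable. By \eqref{eqDense} it is then $\bH$-stable.

For rational $L$ let $\norm{L}_x$ be the covolume of $L\cap\fg_\Z$ for $\norm{\cdot}_x$, with $\norm{0}_x:=1$. Only finitely many $L$ have $\norm{L}_x$ below a given bound, and there is the standard inequality
\begin{equation}\label{eqSub}
\norm{L\cap L'}_x\,\norm{L+L'}_x\leq\norm{L}_x\,\norm{L'}_x .
\end{equation}

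We need three lemmas. The first is a form of the Dani--Margulis non-divergence theorem.

\begin{lem}\label{lemDM}
There is $\ep\in(0,1)$, depending only on $n$, with the following property. Let $\rM$ act linearly on a Euclidean space $E$ of dimension at most $n$, let $D\subset E$ be a lattice and let $\rho>0$. Suppose that $L\cap D$ has covolume at least $\rho^{\dim L}$ for every $\rM$-stable $D$-rational subspace $L$. Then, for some $m\in\rM$, all nonzero vectors of $mD$ have length at least $\ep\rho$.
\end{lem}

\begin{proof}
Rescale so that $\rho=1$. Let $L_1,\dots,L_k$ be the $D$-rational subspaces of covolume less than $1$. None of them is $\rM$-stable. Take a nilpotent $\nu\in\fm$ with a nonzero component in every simple ideal, so that its conjugates span $\fm$. For each $i$, the $m\in\rM$ such that $\Ad(m)\nu$ preserves $L_i$ form a proper analytic subset of $\rM$. So after conjugating $\nu$ we may assume that $u(t):=\exp(t\nu)$ preserves no $L_i$.

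The squared covolume of $u(t)(L_i\cap D)$ is then a nonconstant polynomial in $t$. Thus for large $\tau$ and every $D$-rational $L$, the covolume of $u(t)(L\cap D)$ is at least $1$ for some $t\in[0,\tau]$. Under this condition, \cite[Theorem 5.2]{KM98} says that $u(t)D$ has a nonzero vector shorter than $\ep$ for at most a proportion $C\ep^\alpha$ of the $t\in[0,\tau]$, where $C,\alpha>0$ depend only on $n$. Choose $\ep$ small.
\end{proof}

Put $C_1:=e^{n^2}$.

\begin{lem}\label{lemExpand}
Let $x\in X(\bH)$, and let $L_\infty$ be an eligible subspace that generates a Lie algebra of nilpotent elements. Then there is $x'\in X(\bH)$ such that
\begin{enumerate}
\item $\norm{L}_{x'}\geq C_1^{-1}\norm{L}_x$ for all rational $L$;
\item $\norm{L}_{x'}\geq2\norm{L}_x$ for all nonzero rational $L\subset L_\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
The unipotent group generated by $\exp L_\infty$ is normalized by $\bH$. By \cite[Proposition 3.1]{BT71}, it lies in the unipotent radical of a parabolic $\R$-subgroup that contains its normalizer. Let $\fq$ be the Lie algebra of this parabolic subgroup. Since $\fh$ is $\theta_x$-stable, $\fh\subset\fq\cap\theta_x\fq$.

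Choose a maximal abelian subspace of $\fp_x$ and simple restricted roots for which $\fq$ is standard. Let $\xi$ be the element of this subspace on which the simple roots of $\fq\cap\theta_x\fq$ vanish and the other simple roots equal $1$. Then $\ad\xi$ is self-adjoint for $\langle\cdot,\cdot\rangle_x$, with integer eigenvalues in $[-n,n]$. Its kernel contains $\fh$, and the sum of its positive eigenspaces contains $L_\infty$. So $x':=\exp(-\xi)x$ lies in $X(\bH)$. Both inequalities follow from $\norm{v}_{x'}=\norm{e^{\ad\xi}v}_x$.
\end{proof}

Now set $\eta_1:=\ep/(2n\cdot n!)$ and $\eta:=\eta_1/(2C_1)$, and define
\[
\delta(x):=\min\bigl\{\eta^{-\dim L}\norm{L}_x\bigm| L\text{ eligible}\bigr\}.
\]
The zero subspace is allowed, so $0<\delta(x)\leq1$.

\begin{lem}\label{lemProtect}
For every $x\in X$ there is an eligible subspace $L_\infty$ such that
\begin{enumerate}
\item $\eta^{-\dim L}\norm{L}_x\geq2C_1\delta(x)$ for all eligible $L\not\subset L_\infty$;
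\item $L_\infty$ generates a Lie algebra of nilpotent elements.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L_\infty$ minimize $f(L):=\eta_1^{-\dim L}\norm{L}_x$ among eligible subspaces, as in the construction of Harder--Narasimhan filtrations. For eligible $L$ we have $f(L+L_\infty)\geq f(L_\infty)$, so \eqref{eqSub} gives $f(L)\geq f(L\cap L_\infty)$. If $L\not\subset L_\infty$, it follows that
\[
\eta^{-\dim L}\norm{L}_x=(2C_1)^{\dim L}f(L)\geq(2C_1)^{1+\dim(L\cap L_\infty)}f(L\cap L_\infty)\geq2C_1\delta(x).
\]

For (2) assume $L_\infty\neq0$. Put $D:=L_\infty\cap\fg_\Z$ and let $D^*\subset L_\infty^*$ be the dual lattice. An $\rM$-stable $D^*$-rational subspace is the annihilator of an eligible $L\subset L_\infty$. Its covolume is
\[
\norm{L}_x/\norm{L_\infty}_x\geq\eta_1^{-(\dim L_\infty-\dim L)},
\]
because $f(L)\geq f(L_\infty)$. By Lemma \ref{lemDM} there is $m\in\rM$ such that $(mD)^*$ has no nonzero vector shorter than $\ep/\eta_1$. By Mahler's transference inequality, all successive minima of $mD$ are at most $n!\,\eta_1/\ep=1/(2n)$. So with $y:=m^{-1}x$, the space $L_\infty$ is spanned by vectors $v_i\in\fg_\Z$ with $\norm{v_i}_y\leq1/(2n)$.

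Now $\norm{v}_y$ is the Hilbert--Schmidt norm of $\ad v$ for $\langle\cdot,\cdot\rangle_y$. Hence any nonempty product of the operators $\ad v_i$ has trace at most $1/2$ in absolute value. This trace is an integer, so it is zero. Thus the trace vanishes on the non-unital associative algebra generated by the $\ad v_i$, and all elements of this algebra are nilpotent.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propPush}]
Start with any $x\in X(\bH)$. Take $L_\infty$ from Lemma \ref{lemProtect} and then $x'$ from Lemma \ref{lemExpand}. Let $L$ be nonzero and eligible.

\textit{Case I}, $L\subset L_\infty$. Then $\eta^{-\dim L}\norm{L}_{x'}\geq2\eta^{-\dim L}\norm{L}_x\geq2\delta(x)$.

\textit{Case II}, $L\not\subset L_\infty$. Then $\eta^{-\dim L}\norm{L}_{x'}\geq C_1^{-1}\cdot2C_1\delta(x)=2\delta(x)$.

Therefore $\delta(x')\geq\min\{1,2\delta(x)\}$, and finitely many steps lead to a point $x\in X(\bH)$ with $\delta(x)=1$. Lemma \ref{lemDM} with $D=\fg_\Z$ and $\rho=\eta$ now gives $y\in\rM x\subset X(\bH)$ such that $\norm{v}_y\geq\ep\eta$ for all nonzero $v\in\fg_\Z$. The map from $\rG/\Gamma$ to the space of lattices in $\fg$ is proper. So by Mahler's criterion the set of all $y\in X$ with this property is compact modulo $\Gamma$. It does not depend on $\bH$.
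\end{proof}

\section{Volume and discriminant}\label{secDisc}

Here we prove Theorem \ref{thmDisc}. Let $\hG:=\bG(\Q)\cap\GL(\fg_\Z)$. It is a congruence subgroup and contains $\Gamma$ with finite index. For $\bH$ of noncompact type put $\Lambda:=\hG\cap\rH^+$, which is a lattice in $\rH^+$.

\subsection{Frames}
The semisimple subalgebras of $\fg$ form finitely many $\rG$-conjugacy classes (see \cite[Lemma A.1]{EMV09}, \cite{BDR21}). Each class has a $\theta_{x_0}$-stable member \cite{Mo55}. Fix such representatives $\fh_j$. Let $\bH_j$ be the corresponding connected $\R$-subgroups, and define $\rM_j\leq\rH_j$ as in section \ref{secNondiv}. A \textbf{frame} for $\bH$ is an element $g\in\rG$ with $g\fh_j=\fh$ for some $j$. The index $j$ will always be the one determined by $\bH$.

Extend $B$, $\theta_x$ and the inner products to the exterior powers of $\fg$. If $v$ is the wedge of a basis of a semisimple subalgebra, then by Cauchy--Schwarz
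\begin{equation}\label{eqCS}
0<|B(v,v)|\leq\norm{v}_x^2,\quad\text{with equality if and only if }\theta_xv=\pm v .
\end{equation}
Let $v_j$ be such a wedge for $\fh_j$, of norm one. By \eqref{eqCS} it has minimal length in its $\rG$-orbit. By the real Kempf--Ness theorem \cite{RS90}, this orbit is closed and its vectors of minimal length form one $\rK$-orbit. So every $\theta_{x_0}$-stable conjugate of $\fh_j$ is a $\rK$-conjugate, and
\begin{equation}\label{eqFrames}
X(\bH)=\{gx_0\mid g\text{ is a frame for }\bH\}.
\end{equation}
Let $v_\bH$ be the wedge of a basis of $\fh\cap\fg_\Z$. Then $\hgt(\bH)=\norm{v_\bH}$ and $\disc(\bH)=|B(v_\bH,v_\bH)|$, and every frame $g$ satisfies
\begin{equation}\label{eqPlucker}
v_\bH=\pm\disc(\bH)^{1/2}\,gv_j .
\end{equation}

Since $\bH_j$ is reductive, it is the stabilizer of a vector $w_j$ with closed $\rG$-orbit in a real algebraic representation of $\bG$ \cite[2.3, 3.8]{BHC62}. Every such representation embeds in a sum of copies of $\Q[\bG]\otimes\R$. So we may take all the $w_j$ in one finite-dimensional real representation $W$ that is defined over $\Q$. Fix a $\hG$-stable lattice $W_\Z$ of rational vectors. Fix also an inner product for which $\rK$ is orthogonal and $\fp_{x_0}$ is symmetric. Heights of rational subspaces of $W$ are defined as before. The operator norm of $g\in\rG$ on $W$ is $\pl\norm{g}$.

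The fixed space $W^\bH$ is rational and contains $gw_j$ for every frame $g$. So its pointwise stabilizer is exactly $\bH$. A rational subspace of height $h$ has a basis of lattice vectors of norm $\ll h$, and the kernel of an integer matrix with entries at most $h$ has height $\pl h$. As each of $\fh$ and $W^\bH$ is the annihilator of the other,
\begin{equation}\label{eqHeights}
\hgt(W^\bH)\pl\hgt(\bH)\pl\hgt(W^\bH).
\end{equation}

\begin{lem}\label{lemLoj}
Let $w$ be one of the vectors $v_j$, $w_j$. For every $u\in\rG w$ there is $g\in\rG$ with $gw=u$ and $\norm{g}\pl\norm{u}$. In particular $\bH$ has a frame $g$ with $\norm{g}\pl\hgt(\bH)$.
\end{lem}

\begin{proof}
Let $\psi(s)$ be the supremum of $\min\{\norm{g}\mid gw=u\}$ over the $u\in\rG w$ with $\norm{u}\leq s$. It is finite, because the orbit is closed and the orbit map is open onto it. The function $\psi$ is nondecreasing and semialgebraic, so $\psi(s)\pl s$. The last claim follows from \eqref{eqPlucker}.
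\end{proof}

Fix a Haar measure on each $\rH_j^+$, and let $V(\bH)$ be the covolume of $g^{-1}\Lambda g$ in $\rH_j^+$ for a frame $g$. Automorphisms of $\rH_j^+$ preserve Haar measure, so the choice of $g$ does not matter.

\begin{lem}\label{lemVol}
Every periodic subspace $Y$ with group $\bH$ satisfies $\Vol(Y)\asymp V(\bH)$.
\end{lem}

\begin{proof}
By \eqref{eqFrames}, $Y=g\rH_j^+x_0$ for a frame $g$. The finite subgroups of $\hG$ have bounded order, so $V(\bH)$ is comparable to the volume of $\Lambda\bs Y$. Let $\hG_Y$ be the stabilizer of $Y$ in $\hG$. As $[\hG_Y:\Gamma_Y]\ll1$, it is enough to show that $[\hG_Y:\Lambda]\ll1$.

This index is finite, since $\hG_Y$ acts properly discontinuously on $Y$ and $\Lambda\bs Y$ has finite volume. The tangent spaces $\fh\cap\fp_y$ of $Y$ generate $\fm$. So $\hG_Y$ normalizes $\rM$, and by \eqref{eqDense} it normalizes $\bH$. Fix a neat subgroup $\Gamma'\leq\hG$ of finite index. The image of an element of $\Gamma'\cap\hG_Y$ in $\mathbf N_\bG(\bH)/\bH$ has finite order and is neat \cite[\S17]{Bo69}, so it is trivial. Hence $[\hG_Y:\Lambda]\leq[\hG:\Gamma']\,[\rH_j:\rH_j^+]$.
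\end{proof}

\subsection{Small lattice elements}
For each $j$ fix $\xi_j\in\fh_j\cap\fp_{x_0}$ with a nonzero component in every noncompact simple ideal, and write $a_t:=\exp(t\xi_j)$. Let $E_j$ be the orthogonal complement in $W$ of the $\rM_j$-fixed vectors. Both summands of $W=W^{\rM_j}\oplus E_j$ are $\rH_j$-stable.

\begin{lem}\label{lemFinite}
For each $j$ there are a finite set $Q\subset\rM_j$, a bounded neighborhood $\cO$ of the identity in $\rH_j^+$ and $t_0>0$ with the following property. For every nonzero $w\in E_j$ there is $q\in Q$ such that $\norm{hw}>\norm{w}$ for all $t\geq t_0$ and $h\in\cO a_t\cO q^{-1}$.
\end{lem}

\begin{proof}
Let $p_+$ be the orthogonal projection onto the sum of the positive eigenspaces of $\xi_j$. Suppose that $w\in E_j$ and $p_+(\rM_jw)=\{0\}$. On the span of $\rM_jw$, the element $\xi_j$ has trace zero and no positive eigenvalue, so it acts as zero. The ideal generated by $\xi_j$ is $\fm_j$. Hence $\rM_j$ fixes $w$, and $w=0$.

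By compactness of the unit sphere of $E_j$, there are therefore $c>0$ and a finite $Q$ such that each $w\in E_j$ satisfies $\norm{p_+q^{-1}w}\geq2c\norm{w}$ for some $q\in Q$. If $\cO$ is small, then $\norm{p_+bq^{-1}w}\geq c\norm{w}$ for all $b\in\cO$. The claim follows on taking $t_0$ large.
\end{proof}

We fix these $Q$, $\cO$ and $t_0$. The main external input is property $(\tau)$, whose proof was completed by Clozel \cite{Cl03}. We use it in the uniform form explained in \cite[\S6.7]{EMV09} and \cite[\S4]{EMMV20}:
\begin{quote}
Let $\mathrm S$ be a noncompact almost simple Lie group. Consider all simply connected $\Q$-almost simple groups $\mathbf L$ of bounded dimension such that $\mathrm S$ is a factor of $\mathrm L$, and all congruence subgroups $\Sigma\leq\mathbf L(\Q)$. Then the representations of $\mathrm S$ on the spaces $L^2_0(\Sigma\bs\mathrm L)$ are uniformly isolated from the trivial representation.
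\end{quote}

By \cite[Theorem 3.4]{KM99}, smooth matrix coefficients of these representations decay at a uniform exponential rate. Apply this to the $\Q$-almost simple factors $\mathbf L_i$ of the simply connected cover of $\bH$. The space $\Lambda\bs\rH^+$ is covered by a product of congruence quotients $\Sigma_i\bs\mathrm L_i$. The space $L^2_0$ of this product is a finite orthogonal sum of invariant subspaces, on each of which some $\mathrm L_i$ acts by a multiple of $L^2_0(\Sigma_i\bs\mathrm L_i)$. Every $\mathrm L_i$ has a noncompact factor, and $\xi_j$ has a nonzero component in the corresponding factor of $\rH_j$. So there are constants $\beta,\ell>0$ such that, for every frame $g$ and all $f_1,f_2\in C_c^\infty(g^{-1}\Lambda g\bs\rH_j^+)$,
\begin{equation}\label{eqMix}
\Bigl|\int f_1(z)f_2(za_t)\,d\mu(z)-\int f_1\,d\mu\int f_2\,d\mu\Bigr|\ll e^{-\beta t}\norm{f_1}_{C^\ell}\norm{f_2}_{C^\ell}\qquad(t\geq0).
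\end{equation}
Here $\mu$ is the invariant probability measure, and derivatives are taken along a fixed basis of $\fh_j$.

The next lemma is the standard way to obtain lattice elements from mixing (compare \cite{LM16}).

\begin{lem}\label{lemConnect}
Let $g$ be a frame for $\bH$, let $p,q\in\rH_j^+$ and let $R\geq2+V(\bH)$. Suppose that each of the cosets $\hG gp$ and $\hG gq$ contains an element of norm at most $R$. Then there are $t$ with $t_0\leq t\ll\log R$ and $\lambda\in\Lambda$ such that
\[
g^{-1}\lambda g\in p\,\cO a_t\cO\,q^{-1}.
\]
\end{lem}

\begin{proof}
We may assume that $\bH$ is nontrivial. Let $\cO_r\subset\cO$ be the exponential of the ball of radius $r:=cR^{-2}$ in $\fh_j$, where $c$ is a small constant. Write $gp=\gamma s$ with $\gamma\in\hG$ and $\norm{s}\leq R$. If $\lambda gpb=gpb'$ with $\lambda\in\Lambda$ and $b,b'\in\cO_r$, then $\gamma^{-1}\lambda\gamma=sb'b^{-1}s^{-1}$ is an element of $\hG$ within $O(c)$ of the identity. So $\lambda=1$. Thus $p\cO_r$ injects into $g^{-1}\Lambda g\bs\rH_j^+$, and so does $q\cO_r$.

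Take nonnegative bump functions $f_1,f_2$ supported on the images of these two sets, with $\int f_i\,d\mu\gg r^n/R$ and $\norm{f_i}_{C^\ell}\ll r^{-\ell}$. If $t$ is a large constant multiple of $\log R$, the first integral in \eqref{eqMix} is positive. Then $pba_t=g^{-1}\lambda g\,qb'$ for some $b,b'\in\cO_r$ and $\lambda\in\Lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{thmDisc}}
By Lemma \ref{lemVol} we must show that
\begin{equation}\label{eqDisc}
\disc(\bH)\pl V(\bH)\pl\disc(\bH).
\end{equation}
We may assume that $\bH$ is nontrivial. Both quantities are invariant under conjugation by $\hG$. By Proposition \ref{propPush} and \eqref{eqFrames}, we may therefore assume that $\bH$ has a frame $g$ with $\norm{g}\ll1$. Then $\hgt(\bH)\asymp\disc(\bH)^{1/2}$ by \eqref{eqPlucker}.

\subsubsection*{The first inequality}
For each $q\in Q$ apply Lemma \ref{lemConnect} with $p=1$ and $R\asymp2+V(\bH)$. This gives elements $\lambda_q\in\Lambda$ with $\norm{\lambda_q}\pl V(\bH)$. Their common fixed space $F\subset W$ is rational, contains $W^\bH$ and has height $\pl V(\bH)$.

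By Lemma \ref{lemFinite}, the elements $g^{-1}\lambda_qg$ have no common nonzero fixed vector in $E_j$. So $g^{-1}F\subset W^{\rM_j}$, that is, $\rM$ fixes $F$ pointwise. By \eqref{eqDense} so does $\bH$. Hence $F=W^\bH$, and \eqref{eqHeights} gives $\hgt(\bH)\pl V(\bH)$.

\subsubsection*{The second inequality}
View $\mu$ as a measure on the $\rH_j^+$-orbit of $\hG g$ in $\hG\bs\rG$. Take a one-parameter unipotent subgroup of $\rM_j$ that projects nontrivially to every simple factor. By the Mautner phenomenon its invariant vectors are $\rM_j$-invariant, so by \eqref{eqMix} it is ergodic for $\mu$.

By \cite[Theorem 6.1]{DM93}, all unipotent trajectories that start in a given compact subset of $\hG\bs\rG$ spend at least half of each time interval $[0,\tau]$ in a fixed larger compact set. Apply this to a generic point near $\hG g$. We obtain a compact set $\Omega'\subset\rG$, independent of $\bH$, whose image has $\mu$-measure at least $1/2$. Unfolding gives
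\[
\tfrac12V(\bH)\leq\sum_{\gamma\in\hG/\Lambda}\operatorname{vol}\{h\in\rH_j^+\mid\gamma gh\in\Omega'\}.
\]
Each term is at most $\operatorname{vol}(\rH_j^+\cap\Omega'^{-1}\Omega')\ll1$.

If the term of $\gamma$ is nonzero, then $\gamma w\in\Omega'g^{-1}w$ for every $w\in W^\bH$, so $\norm{\gamma w}\ll\norm{w}$. By \eqref{eqHeights}, $W^\bH$ has a basis of lattice vectors of norm $\pl\hgt(\bH)$. Their images under $\gamma$ are again lattice vectors of norm $\pl\hgt(\bH)$, and these images determine the coset $\gamma(\hG\cap\rH)$. Since $[\hG\cap\rH:\Lambda]\ll1$, the number of nonzero terms is $\pl\hgt(\bH)$. This proves \eqref{eqDisc}.\qed

\section{Proof of Theorems \ref{thmMain} and \ref{thmGen}}\label{secMain}

\subsection{An inequality for Siegel sets}
Let $E$ be $W$ or an exterior power of $\fg$, with its lattice $E_\Z$. For $x=gx_0$ put $\langle v,w\rangle_x:=\langle g^{-1}v,g^{-1}w\rangle$. On exterior powers this agrees with the earlier definition. The following lemma is a variant of an argument of Borel and Harish-Chandra \cite[\S5]{BHC62}. A different quantitative version of that argument appears in \cite{DO22}.

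\begin{lem}\label{lemSiegel}
For all $x\in\cF$, $v\in E_\Z$ and $w\in E$,
\[
|\langle v,w\rangle_x|\ll\norm{v}_x^2\,\norm{w}.
\]
\end{lem}

\begin{proof}
After translating $\omega$ by a fixed element of $\rA$, we can write $x=cpax_0$ with $c\in J$, $p\in\omega$ and $a\in\rA_1$. Let $s_1>s_2>\cdots$ be the eigenvalues of $a$ on $E$, and let $E(s_i)$ be the eigenspaces. The spaces $cpE(s_i)$ are orthogonal for $\langle\cdot,\cdot\rangle_x$. Since $cp$ stays in a compact set, the components $w^{(i)}$ of a vector $w$ in these spaces satisfy
\[
\norm{w^{(i)}}\ll\norm{w},\qquad\norm{w^{(i)}}_x\asymp s_i^{-1}\norm{w^{(i)}}.
\]

All positive roots are at least $1$ on $a$, so $E(s_1)\oplus\dots\oplus E(s_i)$ is $\rP$-stable. It is a sum of weight spaces of $\rA$, and $\rA$ is conjugate under $\rP$ into a $\Q$-split torus. Hence it is rational and belongs to a fixed finite list. The same is then true of
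\[
F_i:=cp\bigl(E(s_1)\oplus\dots\oplus E(s_i)\bigr)=c\bigl(E(s_1)\oplus\dots\oplus E(s_i)\bigr).
\]

Assume $v\neq0$, and let $i$ be minimal with $v\in F_i$. Then $\norm{v^{(i)}}$ is at least the distance from $v$ to $F_{i-1}$, which is $\gg1$ because $v\in E_\Z\setminus F_{i-1}$. So $s_i^{-1}\ll\norm{v}_x$, and
\[
|\langle v,w\rangle_x|\leq\norm{v}_x\,\norm{w^{(1)}+\dots+w^{(i)}}_x\ll\norm{v}_x\,s_i^{-1}\norm{w}\ll\norm{v}_x^2\,\norm{w}.\qedhere
\]
\end{proof}

For a nonzero rational subspace $L\subset E$ and any $x\in X$, define a norm on $L$ by
\[
N_{x,L}(w):=\sup_{0\neq v\in L\cap E_\Z}\frac{|\langle v,w\rangle_x|}{\norm{v}_x^2}.
\]
It depends only on the lattice $L\cap E_\Z$ and on the restriction of $\norm{\cdot}_x$ to $L$. Unlike $\norm{\cdot}_x$, it does not degenerate as $x$ goes to infinity in $\cF$.

\begin{lem}\label{lemNorm}
For all $x\in\cF$ and $w\in L$,
\[
N_{x,L}(w)\ll\norm{w}\ll\hgt(L)\,N_{x,L}(w).
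\]
\end{lem}

\begin{proof}
The first inequality is Lemma \ref{lemSiegel}. It shows that the unit ball of $N_{x,L}$ contains a Euclidean ball of radius $\gg1$ about the origin. Taking $v=w$ shows that $N_{x,L}\geq1$ on nonzero lattice vectors. By Minkowski's convex body theorem, the unit ball has Euclidean volume at most $2^{\dim L}\hgt(L)$. If it contains $w$, then it contains the convex hull of $w$ and the Euclidean ball, which has volume $\gg\norm{w}$. So $\norm{w}\ll\hgt(L)$.
\end{proof}

\begin{coro}\label{coroSiegel}
The following hold.
\begin{enumerate}
\item If $X(\bH)$ meets $\cF$, then $\hgt(\bH)\ll\disc(\bH)$.
\item Let $Y$ be periodic with group $\bH$ and let $\gamma\in\hG$. If both $Y$ and $\gamma Y$ meet $\cF$, then $\norm{\gamma w}\ll\hgt(\gamma W^\bH)\norm{w}$ for all $w\in W^\bH$.
\item If $\gamma\in\hG$, $g\in\rG$ and $\gamma gx_0\in\cF$, then $\norm{\gamma}\ll\norm{g}^2$.
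\end{enumerate}
\end{coro}

\begin{proof}
(1) Let $x\in X(\bH)\cap\cF$ and $v:=v_\bH$. By \eqref{eqCS}, $\theta_xv=\pm v$ and $\norm{v}_x^2=\disc(\bH)$. Lemma \ref{lemSiegel} with $w=\theta_{x_0}v$ gives
\[
\norm{v}^2=|B(v,w)|=|\langle v,w\rangle_x|\ll\disc(\bH)\norm{v}.
\]

(2) Put $L:=W^\bH$. Take $x\in Y\cap\cF$ and $x'\in\gamma Y\cap\cF$, so that $x'=\gamma hx$ with $h\in\rH$. For $w\in L$ we have $\norm{\gamma w}_{x'}=\norm{h^{-1}w}_x=\norm{w}_x$. As $\gamma$ also preserves $W_\Z$, it follows that $N_{x',\gamma L}(\gamma w)=N_{x,L}(w)$. Now apply Lemma \ref{lemNorm} to both sides.

(3) Take $L=E=\fg$ and $x=gx_0$. By Lemma \ref{lemNorm} and Cauchy--Schwarz,
\[
\norm{\gamma w}\ll N_{\gamma x,\fg}(\gamma w)=N_{x,\fg}(w)\ll\norm{g}^2\norm{w}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thmMain}}
Enlarging $\cF$ only strengthens the theorem. The group $\rP$ is transitive on $X$, so after replacing $\omega$ by a compact neighborhood we may assume that $\Gamma\cF^\circ=X$, where $\cF^\circ$ is the interior. We first prove the three claims for $\hG$ in place of $\Gamma$. By Lemma \ref{lemVol} and \eqref{eqDisc}, $V(\bH)\ll T$ and $\disc(\bH)\pl T$.

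\subsubsection*{Proof of (1)}
As $Y\subset X(\bH)$, this follows from Corollary \ref{coroSiegel}(1).

\subsubsection*{Proof of (2)}
Let $\gamma\in\hG$ be such that $\gamma Y$ meets $\cF$. The group $\gamma\bH\gamma^{-1}$ has the same discriminant as $\bH$, and its fixed space is $\gamma W^\bH$. So $\hgt(\gamma W^\bH)\pl T$ by Corollary \ref{coroSiegel}(1) and \eqref{eqHeights}.

By (1) and Lemma \ref{lemLoj}, $\bH$ has a frame $g$ with $\norm{g}\pl T$. Since $gw_j\in W^\bH$, Corollary \ref{coroSiegel}(2) gives $\norm{\gamma gw_j}\pl T$. The stabilizer of $w_j$ in $\rG$ is $\rH_j$, so Lemma \ref{lemLoj} provides $p\in\rH_j$ with
\[
\norm{\gamma gp}\pl T.
\]
After multiplying $p$ on the right by one of finitely many fixed elements, we may assume that $p\in\rH_j^+$. Lemma \ref{lemConnect} now applies to this $p$, to $q=1$ and to some $R\pl T$. It gives $\lambda\in\Lambda$ and $t\ll\log T$ with
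\[
\gamma\lambda\in(\gamma gp)\,\cO a_t\cO\,g^{-1}.
\]
Hence $\norm{\gamma\lambda}\pl T$.

\subsubsection*{Proof of (3)}
Applied to points, (2) recovers the Siegel property: the set $\Xi$ of $\gamma\in\hG$ with $\gamma\cF\cap\cF\neq\emptyset$ is finite. With $\kappa$ as in (2), put
\[
U:=Y\cap\bigcup_{\sigma\in\hG,\ \norm{\sigma}\leq T^\kappa}\sigma^{-1}\cF^\circ .
\]
Given $y\in Y$, choose $\gamma$ with $\gamma y\in\cF^\circ$ and then $\lambda$ as in (2). Then $\lambda^{-1}y\in U$. So the translates of the open set $U$ under $\hG\cap\rH$ cover the connected space $Y$. It follows that this group is generated by the elements $\lambda$ with $\lambda U\cap U\neq\emptyset$. Each of these lies in $\sigma_1^{-1}\Xi\sigma_2$ for some $\sigma_1,\sigma_2$ of norm at most $T^\kappa$, so it has norm $\pl T$.

\subsubsection*{From $\hG$ to $\Gamma$}
The index of $\Gamma\cap\rH$ in $\hG\cap\rH$ is at most $k:=[\hG:\Gamma]$. So every coset has a representative that is a word of length less than $k$ in the generators just found. By Schreier's lemma, $\Gamma\cap\rH$ is generated by words of length less than $2k$. This is (3) for $\Gamma$.

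For (2), write the element $\lambda$ found above as $\lambda'\sigma$, where $\lambda'\in\Gamma\cap\rH$ and $\sigma$ is one of these representatives. Then $\norm{\gamma\lambda'}\leq\norm{\gamma\lambda}\,\norm{\sigma}\pl T$.\qed

\subsection{Proof of Theorem \ref{thmGen}}
By Lemma \ref{lemLoj}, take a frame $g$ with $\norm{g}\pl\hgt(\bH)$. Choose $\gamma\in\Gamma$ with $\gamma gx_0\in\cF$. Then $\norm{\gamma}\pl\hgt(\bH)$ by Corollary \ref{coroSiegel}(3). The periodic subspace $\gamma\rH gx_0$ has group $\gamma\bH\gamma^{-1}$ and meets $\cF$. By Theorem \ref{thmDisc} and \eqref{eqCS}, its volume is $\pl\hgt(\bH)$. Apply Theorem \ref{thmMain}(3) to it and conjugate the generators by $\gamma^{-1}$.\qed

\section{Consequences for Shimura varieties}\label{secShimura}

We now prove Theorems \ref{thmLattice} and \ref{thmParam} and Corollary \ref{coroZP}. Our reference for the basic notions is \cite[Section 2]{DR18}.

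\subsection{Weakly special subvarieties}
The domain $X$ is identified with the symmetric space of $\rG$ by $\theta_x=\Ad x(i)$. A pre-weakly special subvariety has the form $Y=X_1\times\{x_2\}$. Here $X_1\times X_2$ is a connected component of a Shimura subdatum with group $\mathbf L$, decomposed according to a splitting $\mathbf L^{\ad}=\mathbf L_1\times\mathbf L_2$ over $\Q$.

Let $\bH$ be the image in $\bG$ of the product of those noncompact $\Q$-simple factors of the derived group of $\mathbf L$ that map into $\mathbf L_1$. For $x\in Y$ we have $Y=\rH^+x$. Also $\theta_x$ preserves $\fh$, since $x(i)\in\mathbf L(\R)$. So $Y$ is a periodic subspace with group $\bH$. Moreover
\begin{equation}\label{eqDeg}
\Vol(Y)\asymp\deg\pi(Y).
\end{equation}

To see this, note that passing to a neat subgroup of finite index changes both sides by bounded factors. At neat level, the Baily--Borel line bundle restricts to a power of the canonical bundle of $S$. The curvature of its invariant metric is a constant multiple of the K\"ahler form. This metric is good on a toroidal compactification in the sense of \cite[Theorem 3.1, Proposition 3.4]{Mu77}, and it stays good on a normal crossings compactification of $\Gamma_Y\bs Y$ that maps to it. By \cite[Theorem 1.4]{Mu77}, the top self-intersection of the pulled back bundle is the integral of the top power of the curvature over $\Gamma_Y\bs Y$. Finally, $\Gamma_Y\bs Y\to\pi(Y)$ has degree one, because it is injective away from the countably many proper subspaces $Y\cap\gamma Y$ with $\gamma\notin\Gamma_Y$.

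\subsection{Proof of Theorem \ref{thmLattice}}
We have $z\in\gamma Y$ for some $\gamma\in\Gamma$, and then $\gamma Y$ meets $\cF$. By Theorem \ref{thmMain}(2) and \eqref{eqDeg}, we can choose $\gamma$ with $\norm{\gamma}\pl\deg\pi(Y)$.

It remains to lift $\gamma$ to $\Gamma_1$. Let $\bG_1'$ be the derived group of $\bG_1$. The image of $\Gamma_1\cap\rG_1'$ is arithmetic, so it has finite index in $\Gamma$. Thus $\gamma$ is the image of a product $\gamma_0\gamma'$, with $\gamma_0$ in a fixed finite subset of $\Gamma_1$ and $\gamma'\in\Gamma_1\cap\rG_1'$. The map $\rG_1'\to\rG$ is proper and semialgebraic, so the entries of $\gamma'$ are $\pl\norm{\gamma}$ in absolute value. The entries of elements of $\Gamma_1$ have bounded denominators. Hence $H_1(\gamma_0\gamma')\pl\deg\pi(Y)$.\qed

\subsection{Proof of Theorem \ref{thmParam}}
We use the following standard fact.

\begin{lem}\label{lemSemialg}
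Let $\phi$ be a fixed semialgebraic map defined over the real algebraic numbers. For every $d$ there is $d'$ such that $H_{d'}(\phi(u))\pl H_d(u)$ for all $u$ in the domain with $H_d(u)<\infty$.
\end{lem}

\begin{proof}
We may assume that $\phi$ is real valued. Its graph is described by sign conditions on finitely many polynomials $f(u,y)$ with algebraic coefficients. Each fiber of the graph is a single point. So for each $u$, one of the polynomials $f(u,\cdot)$ is nonzero and vanishes at $\phi(u)$. Its coefficients have bounded degree and multiplicative Weil height $\pl H_d(u)$, and the same then holds for its roots. On numbers of degree at most $d'$, each of $H_{d'}$ and the Weil height is polynomially bounded by the other.
\end{proof}

Let $Y$ be pre-special with group $\bH$, and suppose that it meets $\cF$. Put $Z:=\pi(Y)$ and $\Delta:=\Delta(Z)$. We enlarge $d$ finitely many times below.

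\subsubsection*{The element $g$}
Identify $\fg$ with the derived algebra of $\fg_1$. There are finitely many $\rG_1$-conjugacy classes of semisimple subalgebras. From each class that contains the Lie algebra of a connected semisimple $\Q$-subgroup of $\bG_1$, choose one such subgroup. Let $\cR$ be the resulting set.

For $\bF\in\cR$, semialgebraic choice gives a semialgebraic map $\phi_\bF$ over $\Q$ with the following property. To every Pl\"ucker vector of a conjugate of $\mathfrak f$, it assigns an element $g\in\rG_1$ such that $\Ad(g)\mathfrak f$ is that conjugate. Take $\bF$ in the class of $\fh$ and put $g:=\phi_\bF(v_\bH)$. By Lemma \ref{lemSemialg}, Theorem \ref{thmMain}(1) and \eqref{eqDeg},
\[
H_d(g)\pl\hgt(\bH)\pl\Delta .
\]
We have $Y=g\rF^+g^{-1}x$ for every $x\in Y$.

\subsubsection*{The point $x$}
Choose a special point $P\in Z$ with $\Delta(P)\leq\Delta$. By the theorem of Daw and Orr (\cite{DO16}, see also \cite[Section 12]{DR18}), $P$ has a preimage $y\in X$ with $H_d(y)\pl\Delta(P)$, for a constant $d$.

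Apply Lemma \ref{lemSemialg} to a semialgebraic section of the orbit map of a fixed algebraic point of $X$. This shows that $y=g'x_0$ for some $g'\in\rG$ with $\norm{g'}\pl\Delta$. By Corollary \ref{coroSiegel}(3) there is $\sigma\in\Gamma$ with $\sigma y\in\cF$ and $\norm{\sigma}\pl\Delta$. By Theorem \ref{thmLattice}, $\sigma y\in\gamma Y$ for some $\gamma\in\Gamma_1$ with $H_1(\gamma)\pl\Delta$. So $x:=\gamma^{-1}\sigma y$ lies in $Y$. Lemma \ref{lemSemialg}, applied to the action, gives $H_d(x)\pl\Delta$.\qed

\subsection{Proof of Corollary \ref{coroZP}}
For an irreducible subvariety $U\subset S$, let $\langle U\rangle$ be the smallest special subvariety containing it. Given an irreducible $V\subset S$, one calls $U\subset V$ \emph{optimal} if the number $\dim\langle U\rangle-\dim U$ is strictly larger for every irreducible subvariety of $V$ that properly contains $U$. The Zilber--Pink conjecture says that every $V$ has finitely many optimal subvarieties. The large Galois orbits conjecture says that, if $V$ is defined over a finitely generated field $k$, then there are $c,\beta>0$ such that
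\[
[k(P):k]\geq c\,\Delta(\langle P\rangle)^\beta
\]
for all optimal points $P$ of $V$. The latter clearly follows from the former.

For the converse we use two results of Daw and Ren. Both assume the hyperbolic Ax--Schanuel conjecture, which is now a theorem of Mok, Pila and Tsimerman \cite{MPT19}. By \cite[Theorem 14.2]{DR18}, the large Galois orbits conjecture and the statement of Theorem \ref{thmParam} imply that every $V$ has finitely many optimal points. By \cite[Section 8]{DR18}, this finiteness for all Shimura varieties implies the Zilber--Pink conjecture for all of them.\qed

\begin{thebibliography}{EMMV20}

\bibitem[Bh25]{Bh25} B.~R. Bhatta, \emph{Parameter height bounds for the Zilber Pink conjecture for PEL types III and IV}, arXiv:2507.16827.

\bibitem[Bo69]{Bo69} A.~Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, Paris, 1969.

\bibitem[BHC62]{BHC62} A.~Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. \textbf{75} (1962).

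\bibitem[BT71]{BT71} A.~Borel and J.~Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs. I}, Invent. Math. \textbf{12} (1971).

\bibitem[BDR21]{BDR21} M.~Borovoi, C.~Daw and J.~Ren, \emph{Conjugation of semisimple subgroups over real number fields of bounded degree}, Proc. Amer. Math. Soc. \textbf{149} (2021).

\bibitem[Cl03]{Cl03} L.~Clozel, \emph{D\'emonstration de la conjecture $\tau$}, Invent. Math. \textbf{151} (2003).

\bibitem[DM93]{DM93} S.~G. Dani and G.~A. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. \textbf{16} (1993).

\bibitem[Da25]{Da25} C.~Daw, \emph{Unlikely intersections in Shimura varieties and beyond: a survey}, arXiv:2506.02900.

\bibitem[DO16]{DO16} C.~Daw and M.~Orr, \emph{Heights of pre-special points of Shimura varieties}, Math. Ann. \textbf{365} (2016).

\bibitem[DO22]{DO22} C.~Daw and M.~Orr, \emph{Quantitative reduction theory and unlikely intersections}, Int. Math. Res. Not. (2022).

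\bibitem[DO23]{DO23} C.~Daw and M.~Orr, \emph{Lattices with skew-Hermitian forms over division algebras and unlikely intersections}, J. \'Ec. polytech. Math. \textbf{10} (2023).

\bibitem[DR18]{DR18} C.~Daw and J.~Ren, \emph{Applications of the hyperbolic Ax--Schanuel conjecture}, Compos. Math. \textbf{154} (2018).

\bibitem[ELMW25]{ELMW25} M.~Einsiedler, E.~Lindenstrauss, A.~Mohammadi and A.~Wieser, \emph{Effective equidistribution of semisimple adelic periods and representations of quadratic forms}, arXiv:2503.21068.

\bibitem[EMMV20]{EMMV20} M.~Einsiedler, G.~Margulis, A.~Mohammadi and A.~Venkatesh, \emph{Effective equidistribution and property $(\tau)$}, J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem[EMV09]{EMV09} M.~Einsiedler, G.~Margulis and A.~Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. \textbf{177} (2009).

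\bibitem[KM98]{KM98} D.~Kleinbock and G.~Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. \textbf{148} (1998).

\bibitem[KM99]{KM99} D.~Kleinbock and G.~Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. \textbf{138} (1999).

\bibitem[LM16]{LM16} H.~Li and G.~Margulis, \emph{Effective estimates on integral quadratic forms: Masser's conjecture, generators of orthogonal groups, and bounds in reduction theory}, Geom. Funct. Anal. \textbf{26} (2016).

\bibitem[MST23]{MST23} A.~Mohammadi, A.~Salehi Golsefidy and F.~Thilmany, \emph{Diameter of homogeneous spaces: an effective account}, Math. Ann. \textbf{385} (2023).

\bibitem[MPT19]{MPT19} N.~Mok, J.~Pila and J.~Tsimerman, \emph{Ax--Schanuel for Shimura varieties}, Ann. of Math. \textbf{189} (2019).

\bibitem[Mo55]{Mo55} G.~D. Mostow, \emph{Self-adjoint groups}, Ann. of Math. \textbf{62} (1955).

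\bibitem[Mu77]{Mu77} D.~Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. \textbf{42} (1977).

\bibitem[PH26]{PH26} \emph{Pink and mixed Hybrid Conjecture for $\mathcal A_g$}, preprint, arXiv:2612.15064.

\bibitem[RS90]{RS90} R.~W. Richardson and P.~J. Slodowy, \emph{Minimum vectors for real reductive algebraic groups}, J. London Math. Soc. \textbf{42} (1990).

\bibitem[TW03]{TW03} G.~Tomanov and B.~Weiss, \emph{Closed orbits for actions of maximal tori on homogeneous spaces}, Duke Math. J. \textbf{119} (2003).

\bibitem[Ur23]{Ur23} D.~Urbanik, \emph{Sets of special subvarieties of bounded degree}, Compos. Math. \textbf{159} (2023).

\bibitem[Wi24]{Wi24} A.~Wieser, \emph{Effective equidistribution of orbits under semisimple groups on congruence quotients}, arXiv:2407.12760.

\bibitem[ZZ21]{ZZ21} H.~Zhang and R.~Zhang, \emph{Nondivergence on homogeneous spaces and rigid totally geodesics}, arXiv preprint, November 2021.

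\bibitem[ZZ22]{ZZ22} H.~Zhang and R.~Zhang, \emph{Nondivergence of reductive group action on homogeneous spaces}, arXiv:2209.06463.

\end{thebibliography}

\end{document}
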